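# Herman rings on Enriques, K3 and rational surfaces over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct positive-entropy automorphisms of Enriques surfaces with nonempty Fatou set. They can be defined over number fields, and their Herman rings can fill all but an arbitrarily small proportion of the volume. The same holds for their K3 covers. We also give explicit automorphisms of rational surfaces over ℚ(i) with rank-two rotation domains containing no periodic point. Finally, we show that Herman rings occur in real codimension exactly two among Enriques surfaces and among (2,2,2) surfaces. The method is Moncet's degeneration argument, combined with an exact computation of rotation vectors as periods.

## 1. Introduction

Let $f$ be a positive-entropy automorphism of a compact Kähler surface $X$. By Cantat [C1], $X$ is bimeromorphic to a torus, a K3 surface, an Enriques surface or the plane. The *Fatou set* is the largest open set on which $(f^n)_{n\in\mathbb Z}$ is locally equicontinuous. It is empty on tori.

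Put $\operatorname{ex}(\theta)=e^{2\pi i\theta}$, $\mathbb T^2=(\mathbb R/\mathbb Z)^2$ and
$$\mathbb A_r=\{\theta\in(\mathbb C/\mathbb Z)^2:|\operatorname{Im}\theta_1|,|\operatorname{Im}\theta_2|<r\}.$$

**Definition.** A *Herman ring* of $f$ is a Fatou component $U$ that contains no periodic point and admits a holomorphic embedding $j:\mathbb A_r\to U$ with
$$f^N(j(\theta))=j(\theta+\alpha)\tag{1}$$
for some $N\ge1$ and some $\alpha\in\mathbb R^2$ such that $1,\alpha_1,\alpha_2$ are linearly independent over $\mathbb Q$.

In the terminology of [Kr], this is an exotic rotation domain. We write $\alpha\in DC(\gamma,\tau)$, and call $\alpha$ *Diophantine*, if $\operatorname{dist}(k\cdot\alpha,\mathbb Z)\ge\gamma|k|^{-\tau}$ for all nonzero $k\in\mathbb Z^2$.

### Previous results

*K3 surfaces.* McMullen [Mc1] constructed Siegel discs on non-projective K3 surfaces and asked whether the Fatou set can be nonempty on a projective one; see also [C2, FT]. Cao [Cao] recently answered this affirmatively. His surface is a real complete intersection in $(\mathbb P^1)^4$ of Picard number at least 4, and its Fatou set contains a neighbourhood of the real locus. The parameter is found by a topological degree argument, which does not control the field of definition. The construction does not estimate the size of the Fatou set.

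*Enriques surfaces.* To my knowledge, no example with positive entropy and nonempty Fatou set was known.

*Rational surfaces.* McMullen [Mc2] and Bedford–Kim [BK] obtained rotation domains by linearizing at fixed points. Moncet [Mo2] obtained rotations on products of annuli for birational maps that are not automorphisms. Bedford [Be] asked whether a rotation domain must contain a fixed point. Krikorian [Kr] showed that it need not for Hénon maps, and raised the existence problem for surface automorphisms. For rational surfaces I know only of Ushiki's numerical evidence [Us].

### New results

A *Wehler surface* is a smooth surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$. It is a K3 surface, and its three projections to $(\mathbb P^1)^2$ define involutions $s_1,s_2,s_3$. On a K3 or Enriques surface, *volume* means the canonical invariant probability measure.

**Theorem A.** *For every $\varepsilon>0$ there are an Enriques surface $Y$ and an automorphism of $Y$ of entropy $\log(9+4\sqrt5)$, both defined over a number field, whose Herman rings have total volume greater than $1-\varepsilon$.*

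*The K3 cover of $Y$ is a Wehler surface $X$, the automorphism is induced by $f=s_3s_2s_1$, and $(X,f)$ has the same properties. There are also complex Wehler surfaces of Picard number 3 on which the Herman rings of $f$ have volume greater than $1-\varepsilon$.*

Lyapunov exponents vanish on the Fatou set. So in these examples the metric entropy of the volume is at most $\varepsilon$ times the topological entropy.

For the next statement put
$$k_s(x)=(1+sx)(1+s/x),\qquad R_c(x)=\frac{k_{ct}(x)\,k_{t^5/c}(x)}{t^2\,k_t(x)\,k_{t^3}(x)}.$$

**Theorem B.** *Let $\alpha$ be Diophantine, $\lambda=\operatorname{ex}(\alpha_1)$ and $\mu=\operatorname{ex}(\alpha_2)$. For every sufficiently small $t\in\mathbb C^*$, the map*
$$g(x,y)=(x',y'),\qquad y'=\frac{R_\mu(x)}{y},\qquad x'=\frac{R_{1/\lambda}(y')}{x},$$
*is an automorphism of a blow-up of $\mathbb P^1\times\mathbb P^1$ at 16 points. It has entropy $\log(7+4\sqrt3)$ and has a Herman ring.*

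*One may take $\lambda=(3+4i)/5$, $\mu=(5+12i)/13$ and any sufficiently small rational $t\neq0$. The surface and the automorphism are then defined over $\mathbb Q(i)$.*

Thus Herman rings occur, over number fields, in every class of Cantat's list except tori.

**Theorem C.** *In the space of Wehler surfaces, and in the moduli space of Enriques surfaces, the set of surfaces admitting a positive-entropy automorphism with a Herman ring has real Hausdorff codimension exactly 2.*

Theorem C does not concern rank-one rotation domains, so it does not say that the Fatou set is generically empty.

### Method

The starting point is Moncet's idea [Mo1, §5.3]. He lets a Wehler surface degenerate so that the complex entropy stays constant, while on a compact piece the dynamics converges smoothly to an isometry. His piece is the real locus. Filip–Tosatti [FT] used this idea, and Cao [Cao] combined it with Herman's KAM theorem.

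We use the degeneration without any real structure. For Wehler surfaces we work near the eight triple points of a reducible limit, where the volume concentrates; compare the tropical picture of [Fi]. We then compute the rotation vector exactly. In Theorem B it is a pair of logarithms, so Baker's theorem applies. On K3 surfaces it is a pair of period ratios, so it can be prescribed at points with complex multiplication.

Throughout, entropy is computed by the Gromov–Yomdin theorem, as the logarithm of the spectral radius on $H^{1,1}$. Standard facts on K3 and Enriques surfaces are in [BHPV].

## 2. Three lemmas

We write $d\theta=d\theta_1\wedge d\theta_2$, and $\|\cdot\|_r$ for the supremum norm on $\mathbb A_r$. Holomorphic 2-forms on a surface are closed, so their integrals over homotopic tori agree.

The first lemma is a version of the Arnold–Moser theorem. As in Herman [He], an invariant volume removes the usual translation counterterm. We give the proof because our maps preserve no real torus a priori.

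**Lemma 1.** *Given $\gamma,\tau$, there is $\varepsilon_*>0$ with the following property. Let $\alpha\in DC(\gamma,\tau)$, and let $F=\mathrm{id}+\alpha+u$ with $u:\mathbb A_3\to\mathbb C^2$ holomorphic and $\|u\|_3\le\varepsilon_*$. Suppose that $F$ preserves a holomorphic form $\omega=a\,d\theta$ on $\mathbb A_4$, and that*
$$\|a\|_4\le2,\qquad\int_{\mathbb T^2}\omega=1,\qquad\int_{\mathbb T^2}u\,\omega=0.$$
*Then there is a holomorphic embedding $J:\mathbb A_1\to\mathbb A_2$, whose image contains $\mathbb T^2$, such that $F(J(\theta))=J(\theta+\alpha)$.*

*Proof.* Put $r_n=2+2^{-n}$, $d_n=(r_n-r_{n+1})/4$ and $\nu=\tau+3$. Constants $C$ depend only on $\gamma,\tau$. Starting from $(F,\omega)$, we construct $F_n=\mathrm{id}+\alpha+u_n$ and $\omega_n=a_nd\theta$ on $\mathbb A_{r_n}$, with $F_n^*\omega_n=\omega_n$ near $\mathbb T^2$, $\int\omega_n=1$ and $\int u_n\omega_n=0$.

Let $\varepsilon_n=\|u_n\|_{r_n}$ and $m=\int_{\mathbb T^2}u_n\,d\theta$. Fourier series give a solution of
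$$h(\theta+\alpha)-h(\theta)=u_n(\theta)-m$$
with $\|h\|+\|Dh\|\le\eta_n:=Cd_n^{-\nu}\varepsilon_n$ on $\mathbb A_{r_n-d_n}$, where $C\geq1$. Suppose that $\eta_i\le d_i/10$ for $i\le n$. Then $H_n=\mathrm{id}+h$ is injective on this domain and its image contains $\mathbb A_{r_n-2d_n}$. So
$$F_{n+1}=H_n^{-1}F_nH_n,\qquad\omega_{n+1}=H_n^*\omega_n$$
are defined on $\mathbb A_{r_{n+1}}$. The form $\omega_{n+1}$ is invariant, has integral 1, and satisfies $|a_{n+1}|\le2\prod_{i\le n}(1+\eta_i)^2\le4$.

Write $u_{n+1}=m+w$. The relation $H_nF_{n+1}=F_nH_n$ gives
$$w=\big[u_n(\theta+h)-u_n(\theta)\big]+\big[h(\theta+\alpha)-h(\theta+\alpha+m+w)\big].$$
By the Cauchy estimates, $\|w\|_{r_{n+1}}\le Cd_n^{-\nu-1}\varepsilon_n^2$.

The same relation gives $u_n\circ H_n=u_{n+1}+h\circ F_{n+1}-h$. Multiply by $\omega_{n+1}$ and integrate over $\mathbb T^2$. The left side gives $\int u_n\omega_n=0$. The last two terms cancel, because $(h\circ F_{n+1})\,\omega_{n+1}=F_{n+1}^*(h\,\omega_{n+1})$. Hence $\int u_{n+1}\omega_{n+1}=0$. It follows that $|m|\le4\|w\|_{r_{n+1}}$, and so
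$$\varepsilon_{n+1}\le C\,2^{(\nu+1)n}\varepsilon_n^2.$$

If $\varepsilon_*$ is small, induction gives $\varepsilon_n\le2^{-(\nu+2)n}\varepsilon_*$ and $\eta_n\le d_n/10$ for all $n$. The maps $H_0\circ\dots\circ H_n$ converge on $\mathbb A_2$ to a map $J$ with $\|J-\mathrm{id}\|_2<1/10$ and $\|DJ-I\|_2<1/10$. Its restriction to $\mathbb A_1$ has the required properties. ∎

**Lemma 2.** *Let $f$ be an automorphism of a compact surface such that the two multipliers at every periodic point are multiplicatively dependent. Suppose an embedding $j$ satisfies (1), with $1,\alpha_1,\alpha_2$ independent over $\mathbb Q$. Then its image lies in a Herman ring.*

*Proof.* By (1), the image lies in a Fatou component $U$. Suppose $g=f^{Nm}$ fixes $x\in U$, and put $A=Dg(x)$. By equicontinuity, the closure $\Gamma$ of $\{A^n:n\in\mathbb Z\}$ is a compact group. By the hypothesis on multipliers, $\dim\Gamma\le1$. In a chart centred at $x$, any limit of $\frac1n\sum_{k<n}A^{-k}g^k$ linearizes $g$.

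If $A^{n_k}\to I$, then $g^{n_k}\to\mathrm{id}$ near $x$, hence on $U$ by normality and the identity theorem. Therefore $n_km\alpha\to0$ in $\mathbb T^2$. So $A^n\mapsto nm\alpha$ extends to a continuous homomorphism $\Gamma\to\mathbb T^2$. Its image is compact and dense, which contradicts $\dim\Gamma\le1$. ∎

A *convex tube* is a set $\{\operatorname{Im}\theta\in B\}\subset(\mathbb C/\mathbb Z)^2$ with $B$ open and convex. A *standard torus* is a set $\{\operatorname{Im}\theta=\text{const}\}$. The next lemma adapts the classical duality between flux and mean rotation vector.

**Lemma 3.** *Let $g$ be an automorphism of a K3 surface $X$ preserving the holomorphic 2-form $\Omega$. Let $\phi:\mathcal T\to X$ be a holomorphic map from a convex tube, and let $T\subset\mathcal T$ be a standard torus. Suppose $g\phi=\phi F$ near $T$, where $F=\mathrm{id}+v$ takes values in $\mathcal T$ and $v$ is holomorphic and $\mathbb C^2$-valued. Then*
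$$\int_Tv_i\,\phi^*\Omega\ \in\ \Pi:=\Big\{\int_Z\Omega:\ Z\in H_2(X,\mathbb Z)\Big\}\qquad(i=1,2).$$

*Proof.* Take $i=1$. Put $\omega=\phi^*\Omega$, and $H(s,\theta)=\theta+sv(\theta)$ on $[0,1]\times T$. Let $\ell_c\subset T$ be the circle $\operatorname{Re}\theta_1=c$, and let $C_c$ be the cylinder $H([0,1]\times\ell_c)$.

Since $H_1(X,\mathbb Z)=0$, the loop $\phi(\ell_c)$ bounds a chain $D$. Then $\phi(C_c)+D-g(D)$ is a cycle, and its period is $\int_{C_c}\omega$ because $g^*\Omega=\Omega$. This number is continuous in $c$ and lies in the countable group $\Pi$, so it is constant.

A holomorphic 3-form on a surface vanishes. Using Stokes' theorem and $F^*\omega=\omega$, we get
$$0=\int H^*(d\theta_1\wedge\omega)=\int d\theta_1\wedge H^*\omega+\int d(sv_1H^*\omega)=\pm\int_{C_c}\omega+\int_Tv_1\omega.\qquad∎$$

## 3. Rational surfaces: proof of Theorem B

Write $g=\tau_2\tau_1$, with
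$$\tau_1(x,y)=(x,R_\mu(x)/y),\qquad\tau_2(x,y)=(R_{1/\lambda}(y)/x,y).$$
These are higher-degree analogues of the QRT involutions; compare [TGRT].

**The surface.** Let $|c|=1$, $c\ne1$ and $0<|t|<1$. Then $R_c$ has four simple zeros and four simple poles, and
$$R_c(1/x)=R_c(x),\qquad R_c(0)=R_c(\infty)=1.$$
Let $Z_c$ and $P_c$ be its sets of zeros and poles. Let $S$ be the blow-up of the two sets of eight points
$$(Z_\mu\times\{0\})\cup(P_\mu\times\{\infty\}),\qquad(\{0\}\times Z_{1/\lambda})\cup(\{\infty\}\times P_{1/\lambda}).$$

The blow-up of the first set is the closure of $\{yy'=R_\mu(x)\}$ in $(\mathbb P^1)^3$. On it, $\tau_1$ is the regular involution $y\leftrightarrow y'$. It acts on the curves $x=0$ and $x=\infty$ by $y\mapsto1/y$, so it preserves the second set. Hence $\tau_1\in\operatorname{Aut}(S)$. Symmetrically, $\tau_2\in\operatorname{Aut}(S)$.

**Entropy.** Let $H_1,H_2$ be the classes of $\{x=\text{const}\}$ and $\{y=\text{const}\}$. Let $E_1,E_2$ be the sums of the exceptional classes over the two sets, and put $B_i=4H_i-E_i$. The description above gives
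$$\tau_1^*H_1=H_1,\quad\tau_1^*H_2=H_2+B_1,\quad\tau_1^*E_1=8H_1-E_1,\quad\tau_1^*E_2=E_2.$$
So $\tau_1^*B_1=-B_1$ and $\tau_1^*B_2=B_2+4B_1$, and symmetrically for $\tau_2$. On the span of $B_1,B_2$, the map $g^*$ has trace 14 and determinant 1. This plane has signature $(1,1)$, since $B_i^2=-8$ and $B_1\cdot B_2=16$. Its orthogonal complement is negative definite, so the spectral radius is $7+4\sqrt3$.

**Linearization.** For $\xi$ in any fixed compact annulus of $\mathbb C^*$, both $t^2R_c(\xi)$ and $c^{-1}t^2R_c(t^{-2}\xi)$ are products of factors $(1+s\xi^{\pm1})^{\pm1}$ with $s=O(t)$. This is clear for the first. The second equals
$$\frac{(1+t/(c\xi))(1+ct^3/\xi)(1+t^3\xi/c)(1+t^7/(c\xi))}{(1+t/\xi)(1+t^3/\xi)(1+t\xi)(1+t^5/\xi)}.$$
Their logarithms are therefore $O(t)$ and have mean exactly zero on $|\xi|=1$.

Write $(x,y)=\operatorname{ex}(\theta)$, $g(x,y)=t^{-2}\operatorname{ex}(\theta')$ and $g^2(x,y)=\operatorname{ex}(\theta'')$, coordinatewise. For $\theta\in\mathbb A_3$ and small $t$, the four involutions read
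$$\begin{aligned}\theta_2'&=-\theta_2+h_1(\theta_1),&\theta_1'&=-\theta_1-\alpha_1+h_2(\theta_2'),\\ \theta_2''&=-\theta_2'+\alpha_2+h_3(\theta_1'),&\theta_1''&=-\theta_1'+h_4(\theta_2'').\end{aligned}$$
Here each $h_i$ is periodic, is $O(t)$ on $|\operatorname{Im}|<4$, and has mean zero. Thus $\theta''=\theta+\alpha+u$ with
$$u=\big(h_4(\theta_2'')-h_2(\theta_2'),\ h_3(\theta_1')-h_1(\theta_1)\big)=O(t).$$

Each of the four substitutions preserves $d\theta$ up to sign, and preserves the homology class of $\mathbb T^2$ up to sign. So each of the four terms of $u$ has integral zero against $d\theta$. For small $t$, Lemma 1 with $a=1$ gives an embedding satisfying (1) for $g^2$.

**Periodic points.** The map $g$ preserves $dx\wedge dy/(xy)$. The divisor of this form on $S$ is $-D$, where $D$ is the strict transform of the four lines $x,y\in\{0,\infty\}$. At a periodic point outside $D$, the product of the multipliers is 1. On $D$, the map $g$ acts as $(x,y)\mapsto(1/x,1/y)$, so $g^2$ fixes $D$ pointwise and has a multiplier 1 there. Lemma 2 gives a Herman ring.

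**The example.** The numbers $\lambda=(2+i)/(2-i)$ and $\mu=(3+2i)/(3-2i)$ are multiplicatively independent, by unique factorization in $\mathbb Z[i]$. By the Baker–Feldman theorem [Ba, Theorem 3.1], a nonzero integer linear form in fixed logarithms of algebraic numbers, with coefficients bounded by $B\ge2$, has modulus at least $B^{-C}$. Applied to $\log\lambda$, $\log\mu$ and $\log(-1)$, this shows that $\alpha$ is Diophantine. ∎

## 4. Degenerating Wehler surfaces

### 4.1. Notation

Let $\mathcal P$ be the space of polynomials of degree at most 2 in each of $x_1,x_2,x_3$. For $G\in\mathcal P$ and $t\ne0$, consider
$$X_{t,G}:\quad x_1x_2x_3=t\,G(x)\qquad\text{in }(\mathbb P^1)^3.$$
As $t\to0$, it tends to the union of the six faces $x_i\in\{0,\infty\}$.

Index the eight corners by $\sigma\in\{\pm1\}^3$, with local coordinates $w_i=x_i^{\sigma_i}$. In these coordinates the equation is $w_1w_2w_3=tG_\sigma(w)$, where $G_\sigma\in\mathcal P$ has the coefficients of $G$, permuted. Up to sign, the 2-form is given in each chart by
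$$\Omega=\frac1{(2\pi i)^2}\operatorname{Res}\frac{dw_1\wedge dw_2\wedge dw_3}{w_1w_2w_3-tG_\sigma}.$$
It satisfies $s_i^*\Omega=-\Omega$. Put $f=s_3s_2s_1$.

Let $\sigma^i$ be $\sigma$ with its $i$-th sign changed, and let $\sigma^{12}=(\sigma^1)^2$. Label the antipodal pairs $[\sigma]=\{\pm\sigma\}$ by $0,1,2,3$, where $0$ is the pair of $(1,1,1)$ and $i$ is the pair of $(1,1,1)^i$. For $p\in\mathbb C^4$ put
$$\rho_\sigma(p)=\big(p_{[\sigma^1]}-p_{[\sigma]},\ p_{[\sigma^{12}]}-p_{[\sigma^1]}\big).$$
The three indices in this formula are distinct.

Let $\vartheta=2\cos(2\pi/7)$, and let $K=\mathbb Q(\vartheta)$, a totally real cubic field. Set
$$p^*=(0,\ \vartheta,\ \vartheta^2,\ -\vartheta-\vartheta^2).$$
In the plane $K/\mathbb Q$, these entries are the points $(0,0),(1,0),(0,1),(-1,-1)$. No three are collinear, so $1$ and the coordinates of $\rho_\sigma(p^*)$ form a basis of $K$. Taking norms shows that $\rho_\sigma(p^*)$ is Diophantine with exponent 2. The four points do not form a parallelogram, so the numbers $c_j=\operatorname{ex}(p_j^*/2)$ satisfy
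$$c_0c_1\ne c_2c_3,\qquad c_0c_2\ne c_1c_3,\qquad c_0c_3\ne c_1c_2.\tag{2}$$

For $b\in\mathbb C^4$ let
$$G^b=\sum_\sigma\operatorname{ex}(b_{[\sigma]})\,x_1^{1-\sigma_1}x_2^{1-\sigma_2}x_3^{1-\sigma_3}.$$
Let $\mathcal B\subset\mathcal P$ consist of the polynomials whose coefficients differ from those of $G^{p^*/2}$ by less than $1/2$. On $\mathcal B$ define $b_\sigma(G)=\frac1{2\pi i}\log G_\sigma(0)$, with value $p^*_{[\sigma]}/2$ at the centre. All estimates below are uniform in $G\in\mathcal B$ and in $t$.

### 4.2. The rotation vectors

The functions $z=(w_1,w_2,w_3/G_\sigma(w))$ are coordinates on a neighbourhood of the corner $\sigma$, of size independent of $G\in\mathcal B$. In them the surface is $z_1z_2z_3=t$. For $\delta$ below a fixed small constant and $0<|t|<\delta^3$, put
$$N_\sigma(\delta)=\{z_1z_2z_3=t,\ |z_1|,|z_2|,|z_3|<\delta\}.$$
With $z_1=\operatorname{ex}(\theta_1)$ and $z_2=\operatorname{ex}(\theta_2)$, this is a convex tube over a right triangle whose legs have length $\frac1{2\pi}\log(\delta^3/|t|)$. On it,
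$$\Omega=\pm\big(1-w_3\,\partial_3G_\sigma/G_\sigma\big)^{-1}d\theta=\pm(1+O(\delta))\,d\theta.\tag{3}$$
For a holomorphic function $\psi$ on $N_\sigma(\delta)$, define
$$\langle\psi\rangle_\sigma=\int_T\psi\,\Omega\Big/\int_T\Omega.$$
This does not depend on the standard torus $T\subset N_\sigma(\delta)$.

**Proposition 4.** *For small $t\neq0$ there is a holomorphic map $P_t:\mathcal B\to\mathbb C^4$ with*
$$P_t(G)_{[\sigma]}=b_\sigma(G)+b_{-\sigma}(G)+O(|t|^{1/3}),\tag{4}$$
*such that $f^2=\mathrm{id}+v$ on $N_\sigma(\delta)$, with*
$$\langle v\rangle_\sigma=\rho_\sigma(P_t(G)),\qquad v-\langle v\rangle_\sigma=O(\delta).$$
*Moreover, up to sign, $\int_T\Omega$ is the same at all eight corners.*

*Proof.* Write $G_\sigma=A+Bw_i+Cw_i^2$, where $A,B,C$ depend on the other two variables. Then $A(0)=G_\sigma(0)$ and $C(0)=G_{\sigma^i}(0)$. The two roots in $w_i$ of the equation of the surface have product $A/C$. So, from the chart $\sigma$ to the chart $\sigma^i$, the involution $s_i$ is
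$$w_i'=w_i\,C/A=w_i\operatorname{ex}(\ell_{\sigma,i}),\qquad w_j'=w_j\quad(j\ne i),$$
where $\ell_{\sigma,i}=b_{\sigma^i}(G)-b_\sigma(G)+O(|w|)$.

Thus $s_i$ maps $N_\sigma(\delta)$ into $N_{\sigma^i}(M\delta)$ for a constant $M$. In the coordinates $\theta$, it adds $\ell_{\sigma,i}$ to $\theta_i$ when $i=1,2$, and it is the identity when $i=3$. So it sends a standard torus to a torus homotopic to a standard one. Since $s_i^*\Omega=-\Omega$, this proves the last assertion, and also
$$\langle\psi\circ s_i\rangle_\sigma=\langle\psi\rangle_{\sigma^i}.\tag{5}$$

Let $L_\sigma=\frac1{2\pi i}\log G_\sigma$, with $L_\sigma(0)=b_\sigma(G)$. Put $\beta_\sigma=\langle L_\sigma\rangle_\sigma$, which is holomorphic in $G$. Computing it on the torus $|z_1|=|z_2|=|z_3|=|t|^{1/3}$ gives $\beta_\sigma=b_\sigma(G)+O(|t|^{1/3})$.

On the surface, $G_\sigma=w_1w_2w_3/t$. Hence
$$L_{\sigma^i}\circ s_i-L_\sigma=\ell_{\sigma,i},$$
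because the two sides differ by an integer which is $O(\delta)$. By (5),
$$\langle\ell_{\sigma,i}\rangle_\sigma=\beta_{\sigma^i}-\beta_\sigma.\tag{6}$$

Define $P_t(G)_{[\sigma]}=\beta_\sigma+\beta_{-\sigma}$. The six involutions making up $f^2$ visit the corners
$$\sigma,\ \sigma^1,\ \sigma^{12},\ -\sigma,\ -\sigma^1,\ -\sigma^{12},\ \sigma.$$
The coordinate $\theta_1$ changes at steps 1 and 4, and $\theta_2$ at steps 2 and 5. Summing the changes and using (5) and (6) gives $\langle v\rangle_\sigma=\rho_\sigma(P_t(G))$. Each change is a constant plus $O(\delta)$, so $v-\langle v\rangle_\sigma=O(\delta)$ by (3). ∎

Let $\mathcal P^+\subset\mathcal P$ be the subspace on which $G(x)/(x_1x_2x_3)$ is invariant under
$$\iota(x)=(1/x_1,1/x_2,1/x_3).$$
It contains every $G^b$. For $G\in\mathcal B\cap\mathcal P^+$ and small $t$, the surface $X_{t,G}$ avoids the fixed points $(\pm1,\pm1,\pm1)$ of $\iota$. If it is smooth, $X_{t,G}/\iota$ is therefore an Enriques surface. The involution $\iota$ is compatible with the three projections, so it commutes with each $s_i$. Thus $f$ descends to the quotient, with the same entropy.

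**Proposition 5.** *Given $\gamma$, there is $\delta>0$ with the following property. Suppose that $0<|t|<\delta^3$, that $G\in\mathcal B$, that $X_{t,G}$ is smooth, and that $\rho_\sigma(P_t(G))\in DC(\gamma,3)$. Then $N_\sigma(\delta)$ lies in a Herman ring of $f$. If $G\in\mathcal P^+$, its image lies in a Herman ring on the Enriques quotient.*

*Proof.* Let $T\subset N_\sigma(\delta)$ be any standard torus. The translate of $\mathbb A_4$ centred on $T$ lies in $N_\sigma(e^{16\pi}\delta)$. For small $\delta$, Proposition 4 and (3) show that $f^2$ and $\Omega/\int_T\Omega$ satisfy the hypotheses of Lemma 1 on this translate. So $T$ lies in the image of an embedding satisfying (1).

At a periodic point, the product of the multipliers is $\pm1$, so Lemma 2 applies. The standard tori cover the connected set $N_\sigma(\delta)$, which proves the first assertion.

The involution $\iota$ sends the corner $\sigma$ to $-\sigma$. Hence $N_\sigma(e^{16\pi}\delta)$ embeds in the quotient, and the same argument applies there. ∎

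### 4.3. Smoothness and volume

Fix $\kappa>0$ so small that, for $|b-p^*/2|\le2\kappa$, we have $G^b\in\mathcal B$ and the numbers $c_j=\operatorname{ex}(b_j)$ satisfy (2).

**Proposition 6.** *Fix a small $\delta>0$. For all sufficiently small $t\ne0$ and every $p\in\mathbb C^4$ with $|p-p^*|<\kappa$, there is $b$ with $|b-p^*/2|<\kappa$ such that:*

1. *$P_t(G^b)=p$, and the derivative of $b\mapsto P_t(G^b)$ is invertible there;*
2. *$X_{t,G^b}$ is smooth, and its three projections to $(\mathbb P^1)^2$ are finite;*
3. *$\bigcup_\sigma N_\sigma(\delta)$ has volume at least $1-C_\delta/\log(1/|t|)$.*

*Proof.* (1) By (4), $P_t(G^b)=2b+O(|t|^{1/3})$. Apply the Cauchy estimates and the contraction principle.

(2) The intersection of the surface with a face has an equation
$$c+c'y^2+c''z^2+c'''y^2z^2=0,$$
with nonzero coefficients and $cc'''\ne c'c''$, by (2). This curve is smooth, so the surface is smooth along it.

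The curve also contains no fibre of either ruling. The coefficient of $x_i$ in the equation of the surface is $x_jx_k$, so a line contracted by the $i$-th projection would lie in a face. Hence the projections are finite.

A singular point in $(\mathbb C^*)^3$ would be a critical point, with critical value $1/t$, of
$$\Psi=\sum_{j=0}^3c_j(m_j+m_j^{-1}),\qquad m_0=x_1x_2x_3,\quad m_i=x_i^2/m_0\ \ (i=1,2,3).$$
The exponent vectors of the $m_j$ span $\mathbb Q^3$ and sum to zero. So at a critical point, the four numbers $c_j(m_j-m_j^{-1})$ have a common value $d$.

If $|\Psi|$ is large, then $|d|$ is large, and there are signs $\epsilon_j$ with $|m_j^{\epsilon_j}|\asymp|d|$. Since $\prod m_j=1$, we have $\sum\epsilon_j=0$. But then
$$\Psi=\sum_j\big(\epsilon_jd+2c_jm_j^{-\epsilon_j}\big)=O(1/|d|),$$
a contradiction. The critical values are thus uniformly bounded, and the surface is smooth for small $t$.

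(3) Put $L=\log(1/|t|)$. By (3), each $N_\sigma(\delta)$ has $|\Omega|^2$-mass at least a constant times $L^2$. It suffices to show that the complement of their union has mass $O_\delta(L)$.

The eight closed unit polydiscs cover $(\mathbb P^1)^3$, and $N_\sigma(\delta)$ contains the points of the surface with all $|w_i|<\delta':=\delta/4$. So the complement is covered by finitely many regions
$$|x|\le|y|\le1,\qquad\delta'\le|z|\le1,$$
where $(x,y,z)$ is a permutation of the coordinates $w$ at some corner. There the equation is
$$\Phi=xyz-t\big(A(z)+B(z)x^2+C(z)y^2+D(z)x^2y^2\big)=0,$$
with bounded coefficients. Also $A(z)=c+c'z^2$, with $|c|,|c'|\in[\frac12,\frac32]$.

For small $t$, the points of the surface in this region satisfy
$$|\partial_x\Phi|\ge\delta'|y|/2,\qquad|tA(z)|\le2|y|^2.$$
The form $\Omega$ is a constant multiple of $dy\wedge dz/\partial_x\Phi$, and the projection to $(y,z)$ has degree 2. With $m$ denoting planar Lebesgue measure, the mass of the region is at most a constant depending on $\delta$ times
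$$\int_{|z|\le1}\int_{|tA(z)|/2\le|y|^2\le1}\frac{dm(y)}{|y|^2}\,dm(z)=\pi\int_{|z|\le1}\log\frac2{|tA(z)|}\,dm(z)=O(L).\qquad∎$$

Let $h_1,h_2,h_3$ be the classes pulled back from the three factors. When the projections are finite,
$$s_i^*h_i=-h_i+2h_j+2h_k,\qquad s_i^*h_j=h_j\quad(j\ne i).$$
On the span of the $h_i$, which contains an ample class, $f^*$ has characteristic polynomial $(x+1)(x^2-18x+1)$. So $f$ has entropy $\log(9+4\sqrt5)$, as in [Mo1].

## 5. Periods and complex multiplication

For a rational quadratic space $V$ of signature $(2,n)$, let
$$\mathcal D_V=\{[\Omega]\in\mathbb P(V_{\mathbb C}):\ \Omega^2=0,\ \Omega\cdot\overline\Omega>0\}.$$
We use two cases.

- For the family $\mathcal P$, let $V=\langle h_1,h_2,h_3\rangle^\perp\subset H^2(X,\mathbb Q)$. Here $n=17$.
- For the family $\mathcal P^+$, let $V$ be the $(-1)$-eigenspace of $\iota^*$. Here $n=10$, and $\mathcal D_V$ is the period domain of Enriques surfaces.

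**Lemma 7.** *Fix $t\ne0$. In both cases, the local period map $G\mapsto[\Omega]\in\mathcal D_V$ is a submersion wherever $X=X_{t,G}$ is smooth and, in the second case, $\iota$ acts freely.*

*Proof.* We construct a local section through $G$. By the local Torelli theorem, the base of the universal deformation of $X$ is open in the K3 period domain. Restrict the deformation to $\mathcal D_V$.

The classes $h_i$ are orthogonal to $V$, so the corresponding line bundles deform. The restriction sequence from $(\mathbb P^1)^3$ shows that each has $h^0=2$ and no higher cohomology. So their sections deform too. This gives a holomorphic family of embeddings in $(\mathbb P^1)^3$, and hence of equations extending the given one.

In the second case, $\iota$ acts on the universal deformation and fixes $\mathcal D_V$ pointwise, so it extends fibrewise. It induces a nontrivial involution of each factor $\mathbb P^1$. We put this involution in the form $x\mapsto1/x$ by a holomorphically varying coordinate extending the given one. Each equation is then an eigenvector of $\Phi(x)\mapsto(x_1x_2x_3)^2\Phi(\iota x)$. By continuity the eigenvalue is 1, so the section takes values in $\mathcal P^+$. ∎

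Call a period *CM* if its rational transcendental Hodge structure is one-dimensional over a CM field of Hodge endomorphisms. We use the theorem of Piatetski-Shapiro and Shafarevich [PS] (see also [Ri]): *a projective K3 surface with CM period is defined over a number field.*

We also use three facts on nondegenerate quadratic spaces [Se, Chapter IV].

- *Witt.* An injective isometry from any subspace into the space extends to an isometry of the space.
- *Meyer.* An indefinite rational space of dimension at least 5 is isotropic.
- *Hasse–Minkowski.* If $M,V$ are rational, $M_{\mathbb R}$ embeds in $V_{\mathbb R}$, and $\dim V-\dim M\ge3$, then $M$ embeds in $V$. This follows by induction on $\dim M$, since a form of rank at least 4 represents every nonzero rational number that it represents over $\mathbb R$.

The next proposition says that CM points remain dense after a few periods have been prescribed in $K$.

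**Proposition 8.** *Let $V$ have signature $(2,n)$ with $n\ge10$. Let $W\subset V$ have dimension at most 4, and let $\varphi:W\to K\subset\mathbb R$ be $\mathbb Q$-linear. Then CM periods are dense in*
$$\mathcal S=\{\Omega\in V_{\mathbb C}:\ \Omega^2=0,\ \Omega\cdot\overline\Omega>0,\ \Omega\cdot w=\varphi(w)\text{ for all }w\in W\}.$$

*Proof.* For $x\in K$, write $x_0=x,x_1,x_2$ for its real conjugates. Let $\varphi_0:W_{\mathbb R}\to\mathbb R$ be the linear extension of $\varphi$. A vector $\Omega=A+iB$ belongs to $\mathcal S$ exactly when
$$A^2=B^2=:r>0,\qquad A\cdot B=0,\qquad A\cdot w=\varphi_0(w),\qquad B\cdot w=0\quad(w\in W_{\mathbb R}).\tag{7}$$
Let $O\subset\mathcal S$ be open and nonempty.

*Step 1: varying $r$.* Take $A+iB\in O$. Choose a nonzero real vector $u$ orthogonal to $W$, $A$ and $B$. Then $u^2<0$. For small $s\ne0$, replace $A$ by $A+su$ and rescale $B$. This gives points of $O$ with $A\notin W_{\mathbb R}$, whose values of $r$ fill an open interval $I$.

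At such a point, for $0\neq w\in W_{\mathbb R}$, the vector $w-\varphi_0(w)A/r$ is nonzero and orthogonal to $A$ and $B$. Its square is therefore negative. So $w^2-\varphi_0(w)^2/r$ is negative definite on $W_{\mathbb R}$ for $r\in I$.

Fix $r\in I$. Since $K$ is dense in $\mathbb R^3$, we can choose $\xi\in K$ with $(\xi_0,\xi_1,\xi_2)$ close to $(1/r,0,0)$ and $\xi_1,\xi_2<0$. Then $1/\xi_0\in I$, and the rational form
$$q(w)=w^2-\operatorname{Tr}\big(\xi\varphi(w)^2\big)$$
is negative definite on $W$.

*Step 2: the real part.* Write $K_\xi$ for $K$ with the form $\operatorname{Tr}(\xi x^2)$. The space $M=K_\xi\perp(W,q)$ has signature $(1,2+\dim W)$, so it embeds in $V$ by Hasse–Minkowski. The map $w\mapsto(\varphi(w),w)$ is an injective isometry from the subspace $W\subset V$ into $M$. By Witt's theorem, we may choose the embedding $M\subset V$ so that this map is the inclusion of $W$.

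*Step 3: the imaginary part.* The space $M^\perp$ has dimension at least 5 and exactly one positive direction. By Meyer's theorem, it contains $H\perp\langle-c\rangle$, where $H$ is a hyperbolic plane and $c\in\mathbb Q_{>0}$.

Choose a generator $\zeta$ of $K$ such that $\zeta_0$ lies between $\zeta_1$ and $\zeta_2$. Let $Q$ be its minimal polynomial, and put $\eta=-c/Q'(\zeta)$. Then $\eta_0>0$ and $\eta_1,\eta_2<0$. Euler's trace identities give
$$\operatorname{Tr}\eta=\operatorname{Tr}(\eta\zeta)=0,\qquad\operatorname{Tr}(\eta\zeta^2)=-c.$$
So in $K_\eta$, the vector $\zeta$ has square $-c$, and its orthogonal complement contains the isotropic vector 1. Hence $K_\eta\simeq H\perp\langle-c\rangle$, and we embed $K_\eta$ in $M^\perp$.

*Step 4: a CM point of $\mathcal S$.* Let $\Lambda=K_\xi\perp K_\eta\subset V$. Define $\Omega^*=A^*+iB^*\in\Lambda_{\mathbb C}$ by
$$\Omega^*\cdot(x,y)=x_0+i\sqrt{\eta_0/\xi_0}\;y_0.$$
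Then (7) holds with $r=1/\xi_0$. Also $A^*\notin W_{\mathbb R}$, because $A^*$ has zero component in the second summand of $M_{\mathbb R}$, while nonzero vectors of $W_{\mathbb R}$ do not.

Since $\eta/\xi$ is totally positive, $E=K(\sqrt{-\eta/\xi})\subset\mathbb C$ is a CM field. Pairing with $\Omega^*$ identifies $\Lambda$ with $E$, so $\Lambda$ is the transcendental space of $\Omega^*$. The form on $\Lambda$ becomes $\operatorname{Tr}_{K/\mathbb Q}(\xi z\bar z)$. Multiplication by $E$ preserves $\mathbb C\Omega^*$, its conjugate, and their orthogonal complement. Hence $\Omega^*$ is CM.

*Step 5: moving it into $O$.* By Step 1, there is $A+iB\in O$ with $r=1/\xi_0$ and $A\notin W_{\mathbb R}$. The sum $W_{\mathbb R}\oplus\mathbb RA\oplus\mathbb RB$ is direct, and likewise for $A^*,B^*$. By (7) and Witt's theorem, some real isometry fixing $W$ pointwise sends $\Omega^*$ to $A+iB$.

Let $\Gamma\subset\mathrm O(V)$ be the pointwise stabilizer of $W$. Choose a rational complement $W_1$ of $W\cap W^\perp$ in $W^\perp$. Then $W_1$ is nondegenerate, and $\Gamma$ is the semidirect product of $\mathrm O(W_1)$ with the kernel of its action on $W^\perp/(W\cap W^\perp)$. This kernel is unipotent, since it acts trivially on the graded pieces of $W\cap W^\perp\subset W^\perp\subset V$.

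Rational points are dense in the real points of both factors: use reflections for the first and the exponential map for the second. So some $g\in\Gamma(\mathbb Q)$ has $g\Omega^*\in O$, and $g\Omega^*$ is CM. ∎

## 6. Proofs of Theorems A and C

Almost every vector of $\mathbb R^2$ is Diophantine with exponent 3. So we can fix $\gamma>0$ such that
$$\mathcal E=\{p\in\mathbb R^4:\ |p-p^*|<\kappa,\ \rho_\sigma(p)\in DC(\gamma,3)\text{ for all }\sigma\}$$
contains $p^*$ and has positive measure. Take $\delta$ from Proposition 5. Then fix $t$, with $0<|t|<\delta^3$, so small that Proposition 6 applies and gives volume greater than $1-\varepsilon$.

For $p\in\mathcal E$, let $G^b$ be given by Proposition 6. Choose a ball $\mathcal U_p\subset\mathcal B$ centred at $G^b$ on which the following open conditions hold:

- $X_{t,G}$ is smooth and has finite projections;
- $\bigcup_\sigma N_\sigma(\delta)$ has volume greater than $1-\varepsilon$;
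- $P_t$ is a submersion, and so is its restriction to $\mathcal U_p^+=\mathcal U_p\cap\mathcal P^+$.

The volume condition is open because, in the coordinates $\theta$, the domain $N_\sigma(\delta)$ does not depend on $G$, while the density (3) and the total mass vary continuously.

### Proof of Theorem A

Trivialize the cohomology over $\mathcal U^+=\mathcal U^+_{p^*}$. Let $e_0$ be Poincaré dual to a standard torus at one corner, so that $\Omega\cdot e_0\neq0$.

Each function $P_t(G)_i-P_t(G)_0$ is an integer combination of coordinates of the vectors $\rho_\sigma(P_t(G))$. By Proposition 4 and Lemma 3 applied to $f^2$, for each $G$ there are integral classes $e_1,e_2,e_3$ with
$$P_t(G)_i-P_t(G)_0=\frac{\Omega\cdot e_i}{\Omega\cdot e_0}\qquad(i=1,2,3).\tag{8}$$
There are only countably many classes, and both sides are holomorphic in $G$. By Baire's theorem and the identity theorem, a single choice of $e_1,e_2,e_3$ works throughout $\mathcal U^+$.

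Replace $e_0,\dots,e_3$ by their orthogonal projections to $V$. This does not affect (8). They are linearly independent, because the three functions in (8) have independent differentials. Let $W$ be their span, and define
$$\varphi(e_0)=1,\qquad\varphi(e_i)=p_i^*-p_0^*\in K.$$

The period at the centre of $\mathcal U^+$, normalized by $\Omega\cdot e_0=1$, lies in the set $\mathcal S$ of Proposition 8. By Lemma 7, the period map is open. So there is $G\in\mathcal U^+$ whose normalized period is a CM point of $\mathcal S$. By (8),
$$\rho_\sigma(P_t(G))=\rho_\sigma(p^*)\in DC(\gamma,3)\quad\text{for all }\sigma.$$
By Proposition 5, the Herman rings have volume greater than $1-\varepsilon$, both on $X=X_{t,G}$ and on $Y=X/\iota$. The entropy was computed at the end of Section 4.

By [PS], $X$ has a model over $\overline{\mathbb Q}$. A K3 surface has no vector fields and has $H^1(\mathcal O)=0$, so its automorphisms and line bundles are the same over $\overline{\mathbb Q}$ as over $\mathbb C$. Therefore $X$, its Wehler structure, $f$ and $\iota$ are defined over a number field. So are $Y$ and the induced automorphism.

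For the last assertion, take a Lebesgue density point $p$ of $\mathcal E$ and use the full ball $\mathcal U_p$. In holomorphic coordinates extending $P_t$, the set $P_t^{-1}(\mathcal E)$ has positive measure in $\mathbb R^4\times\mathbb C^{23}$. A proper complex analytic subset meets $\mathbb R^4\times\mathbb C^{23}$ in a null set. By Lemma 7, the loci $\{\Omega\cdot v=0\}$, for $0\ne v\in\langle h_1,h_2,h_3\rangle^\perp$ rational, are countably many proper analytic subsets. So some $G\in\mathcal U_p\cap P_t^{-1}(\mathcal E)$ avoids them all. The corresponding surface has Picard number 3, and Proposition 5 applies at every corner. ∎

### Proof of Theorem C

By Lemma 7, it suffices to work locally in $\mathcal D_V$. For Enriques surfaces we use that the moduli space is an open subset of a discrete quotient of $\mathcal D_V$.

*The codimension is at most 2.* Take a density point $p$ of $\mathcal E$, and fix $\sigma$. The map $\rho_\sigma\circ P_t$ is a submersion to $\mathbb C^2$, both on $\mathcal U_p$ and on $\mathcal U_p^+$. By the argument giving (8), it factors through the period map. Every neighbourhood of $\rho_\sigma(p)$ meets $DC(\gamma,3)$ in a subset of $\mathbb R^2$ of positive area. So the preimage of $DC(\gamma,3)$ has Hausdorff codimension 2. By Proposition 5, its points have Herman rings.

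*The codimension is at least 2.* Suppose an automorphism of a Wehler or Enriques surface has a Herman ring. In the Enriques case, precompose $j$ with $\theta\mapsto2\theta$ and lift to the K3 cover. An automorphism of a projective K3 surface multiplies $\Omega$ by a root of unity. After passing to an iterate, we obtain in both cases an automorphism $g$ with $g^*\Omega=\Omega$, and an immersion $j$ with $g(j(\theta))=j(\theta+\alpha)$, where $1,\alpha_1,\alpha_2$ are independent over $\mathbb Q$.

The form $j^*\Omega$ is invariant under translation by $\alpha$, so it is a nonzero constant multiple of $d\theta$. By Lemma 3, there are $e_0,e_1,e_2\in V$ with $\Omega\cdot e_0\ne0$ and
$$\alpha_i=\frac{\Omega\cdot e_i}{\Omega\cdot e_0}\in\mathbb R\qquad(i=1,2).$$
These three rational classes are linearly independent, because $1,\alpha_1,\alpha_2$ are.

Fix such a triple, and regard the two ratios as a holomorphic map $(\alpha_1,\alpha_2)$ from $\mathcal D_V\cap\{\Omega\cdot e_0\ne0\}$ to $\mathbb C^2$. On the tangent space $\Omega^\perp/\mathbb C\Omega$, the differential of $\alpha_i$ is a nonzero multiple of pairing with $e_i-\alpha_ie_0$. So the map is a submersion unless $\Omega$ lies in the complex span of $e_0,e_1,e_2$. That exceptional set has complex dimension at most 2, whereas $\dim\mathcal D_V\ge10$. Hence the preimage of $\mathbb R^2$ has real codimension at least 2. There are only countably many triples, which completes the proof. ∎
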